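\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ad}{ad}

\title{The section problem for surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
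We prove that the existence of a section is undecidable for surface bundles over surfaces. The base and the fibre can be fixed in advance: the base may have any genus at least three, and the fibre any sufficiently large genus. It is also undecidable whether the induced map of profinite fundamental groups splits. The same construction produces bundles that have no section although every finite quotient and every nilpotent quotient of the fibre group yields a split extension.
\end{abstract}

\maketitle

\section{Introduction}

One of the first things that one asks of a fibre bundle is whether it has a section. When the base $\Sigma_h$ and the fibre $\Sigma_g$ are closed oriented surfaces, with $h\geq 1$ and $g\geq 2$, this is a question in group theory. The bundle $E\to\Sigma_h$ is determined by its monodromy $\pi_1\Sigma_h\to\Mod(\Sigma_g)$, and it has a section exactly when the extension
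\begin{equation}\label{e:ext}
1\to\pi_1\Sigma_g\to\pi_1E\to\pi_1\Sigma_h\to 1
\end{equation}
splits. Since the kernel is non-abelian, classical obstruction theory does not settle the matter. The existence of sections and multisections is the subject of a problem of Mess \cite[Problem 2.17]{Kirby}, and the Birman exact sequence, which is the universal example, does not even split virtually when $g\geq4$ \cite{ChenSalter}. Abelianising the kernel of \eqref{e:ext} gives a computable obstruction, which goes back to Morita \cite{Morita} and was studied in this setting by Hillman \cite{Hillman}. Li, Litt, Salter and Srinivasan \cite{LLSS} found a second obstruction, coming from the two-step nilpotent quotient of the kernel, and used bundles without sections to verify cases of Grothendieck's section conjecture. These obstructions supply necessary conditions. They leave open the underlying problem: is there an effective criterion that tells one, from the monodromy, whether there is a section?

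We shall show that there is not.

\begin{thmA}\label{t:main}
Fix $h\geq 3$. For every sufficiently large $g$, no algorithm can decide whether a given $\Sigma_g$-bundle over $\Sigma_h$ has a section.
\end{thmA}

More precisely, there is a recursive sequence of monodromy representations $\pi_1\Sigma_h\to\Mod(\Sigma_g)$ for which the set of bundles with a section is recursively enumerable and non-recursive. A monodromy representation may be specified by a list of $2h$ automorphisms of $\pi_1\Sigma_g$ or by a list of $2h$ words in Dehn twists; an exhaustive search converts either description into the other. Note that all three groups in \eqref{e:ext} have solvable word problem, and that the outer two are fixed.

The arithmetic applications concern profinite completions. Let us say that $E$ has a \emph{profinite section} if the surjection $\widehat{\pi_1E}\to\widehat{\pi_1\Sigma_h}$ has a continuous homomorphic right inverse. A naive search will find a section if there is one, whereas it is the \emph{absence} of a profinite section that can be certified by a finite computation. The two problems are therefore of opposite logical types. The second is also unsolvable.

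\begin{thmA}\label{t:prof}
Fix $h\geq 3$. For every sufficiently large $g$, no algorithm can decide whether a given $\Sigma_g$-bundle over $\Sigma_h$ has a profinite section.
\end{thmA}

Both theorems come from a single construction, which turns a word in an arbitrary finitely presented group into a surface bundle.

\begin{thmA}[Bundles from words]\label{t:enc}
Let $Q=\gen{X\mid\cR}$ be a finitely presented group and let $h\geq 3$. For every sufficiently large $g$, one can compute from each word $w\in F(X)$ the monodromy of a $\Sigma_g$-bundle $E_w\to\Sigma_h$ such that:
\begin{enumerate}
\item $E_w$ has a section if and only if $w=1$ in $Q$;
\item $E_w$ has a profinite section if and only if $w=1$ in every finite quotient of $Q$.
\end{enumerate}
\end{thmA}

If $Q$ is not residually finite then the two conditions differ. This shows that the obstructions mentioned above remain incomplete however far one continues them down the lower central series, and even if one adds all of the obstructions that come from finite quotients.

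\begin{thmA}\label{t:local}
Fix $h\geq 3$. For every sufficiently large $g$ there is a $\Sigma_g$-bundle $E\to\Sigma_h$ that has a profinite section but no section. Moreover, $\pi_1E/K\to\pi_1\Sigma_h$ splits whenever $K<\pi_1\Sigma_g$ is normal in $\pi_1E$ and $\pi_1\Sigma_g/K$ is finite or nilpotent.
\end{thmA}

The section conjecture predicts that, for a smooth projective curve of genus at least two over a number field, a profinite section can exist only if there is a rational point. Theorem \ref{t:local} says that the purely topological counterpart of this prediction is false. We make no claim that our bundles are holomorphic.

In Section \ref{s:prelim} we translate the section problem into an equation and record the undecidability results that we need. Section \ref{s:plan} outlines the proof of Theorem \ref{t:enc} and identifies the earlier ideas on which it draws. Section \ref{s:cl} provides the groups that will obstruct sections, and Section \ref{s:slide} the automorphisms that will produce them. Theorem \ref{t:enc} is proved in Section \ref{s:proof}, and the other theorems are deduced from it in Section \ref{s:cons}.

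\section{Sections and splittings}\label{s:prelim}

We write $[a,b]=aba^{-1}b^{-1}$ and $\ad(a)(b)=aba^{-1}$, and we compose automorphisms from right to left. All bundles are oriented. Throughout, $\pi$ denotes the fundamental group of a closed oriented surface of genus $g\geq 2$, and
\[
\pi_1\Sigma_h=\gen{\alpha_1,\beta_1,\dots,\alpha_h,\beta_h\mid\omega},\qquad \omega=[\alpha_1,\beta_1]\cdots[\alpha_h,\beta_h].
\]

\begin{definition}
A \emph{monodromy datum} is a list $(A_1,B_1,\dots,A_h,B_h)$ of orientation-preserving automorphisms of $\pi$ such that
\[
[A_1,B_1]\cdots[A_h,B_h]=\ad(\delta)
\]
for some $\delta\in\pi$. We call $\delta$ the \emph{defect}. It is unique, since $\pi$ has trivial centre.
\end{definition}

By the theorems of Dehn--Nielsen--Baer and Earle--Eells (see \cite{FM}), a monodromy datum defines a homomorphism $\pi_1\Sigma_h\to\Mod(\Sigma_g)$, and hence a bundle $E\to\Sigma_h$. Its fundamental group is
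\[
\G=(\pi\rtimes F_{2h})/\ncl{\delta^{-1}\omega},
\]
where the free generators $\alpha_i,\beta_i$ of $F_{2h}$ act on $\pi$ by $A_i,B_i$. We shall use the same letters for their images in $\G$.

\begin{lemma}\label{l:eq}
The bundle $E$ has a section if and only if there are $u_i,v_i\in\pi$ such that
\begin{equation}\label{e:eq}
[u_1\alpha_1,v_1\beta_1]\cdots[u_h\alpha_h,v_h\beta_h]=1
\end{equation}
in $\G$. It has a profinite section if and only if, for each finite quotient of $\G$, there are $u_i,v_i\in\pi$ such that \eqref{e:eq} holds in that quotient.
\end{lemma}

\begin{proof}
The solutions of \eqref{e:eq} are the splittings of \eqref{e:ext}. As $E$ and $\Sigma_h$ are aspherical, a splitting is induced by a map $\Sigma_h\to E$ whose composite with the projection is homotopic to the identity. Lifting this homotopy gives a section.

The kernel of $\widehat\G\to\widehat{\pi_1\Sigma_h}$ is the closure of the image of $\pi$. So a profinite section is the same thing as a solution of \eqref{e:eq} in $\widehat\G$ with the $u_i,v_i$ in this closure. By compactness, such a solution exists if and only if there is one in each finite quotient.
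\end{proof}

We shall need only one way of showing that there is no section.

\begin{lemma}\label{l:obs}
Let $f:\pi\to P$ be a homomorphism with $fA_i=fB_i=f$ for all $i$. Suppose that $\zeta=f(\delta)$ is central in $P$, that $\zeta^2=1$, and that $\zeta$ is not a product of $h$ commutators in $P$. Then $E$ has no section. If $P$ is finite then $E$ has no profinite section.
\end{lemma}

\begin{proof}
Let $D_8$ be the dihedral group of order $8$, with central involution $\epsilon$. Map $F_{2h}$ to $D_8$ by sending $\alpha_1,\beta_1$ to a generating pair and killing the other generators, so that $\omega\mapsto\epsilon$. Since $f$ is invariant, this map and $f$ combine to give a homomorphism $\pi\rtimes F_{2h}\to P\times D_8$. It sends $\delta^{-1}\omega$ to the central involution $(\zeta,\epsilon)$, and so induces
\[
\G\to (P\times D_8)/\gen{(\zeta,\epsilon)}.
\]
The left-hand side of \eqref{e:eq} maps to the class of $\big(\prod_i[f(u_i),f(v_i)],\,\epsilon\big)$. This class is trivial only if $\prod_i[f(u_i),f(v_i)]=\zeta$, which is excluded. Now apply Lemma \ref{l:eq}.
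\end{proof}

Our sources of undecidability are the following. The first item is the Novikov--Boone theorem \cite{Novikov,Boone}. The second is due to Slobodskoi \cite{Slob}; we use the formulation that Bridson and Wilton extracted from his work \cite[Theorem 2.1]{BW}.

\begin{theorem}\label{t:seed}
\begin{enumerate}
\item There is a finitely presented group in which the set of words that represent the identity is not recursive.
\item There is a finitely presented group in which the set of words that die in every finite quotient is not recursive.
\end{enumerate}
\end{theorem}

\section{An outline of the proof of Theorem \ref{t:enc}}\label{s:plan}

Only the first two handles of the base will carry non-trivial monodromy. Each of the first three handles has its own task.

\subsection*{The first handle: creating a defect}
We cut the fibre into two homeomorphic halves. The Dehn twist along the cut commutes with an involution that exchanges the halves, but their lifts to $\Aut(\pi)$ commute only up to conjugation by a loop $\delta$ in the cut. Bundles over the torus of this kind, built from a multitwist and a symmetry, were used in \cite{LLSS}. What matters for us is that the two lifts preserve a great many homomorphisms $f$: essentially all of those that treat the halves alike and send $\delta$ to a central involution.

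\subsection*{The second handle: inserting the word}
Sliding the two feet of a tube around disjoint parts of the fibre gives an action of $F\times F$ on $\pi$, where $F$ is free. On the core $p$ of the tube this has the form $p\mapsto u^{-1}pv$, familiar from Miller's work on free-by-free groups \cite{Miller}. Inside $F\times F$ lies Mihailova's subgroup $M$ \cite{Mih}, whose membership problem is the word problem of a given group. The subgroup $M$ has too many generators to be carried by one handle. We therefore place them in different copies of a subsurface and recover the commutator subgroup $[M,M]$ from their product and a shift, as in the two-generator embedding theorem of B.\,H.~Neumann and H.~Neumann \cite{NN}. The outcome is that if $w=1$ then the monodromy group contains an automorphism $\psi$ for which $p^{-1}\psi(p)$ is conjugate to $\delta$.

\subsection*{The third handle: cancelling the defect}
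A handle of the base with trivial monodromy can be slid around the rest of the base so as to acquire any monodromy that occurs there. If $\psi$ occurs, this allows us to cancel the defect and obtain a section (Lemma \ref{l:third}).

\subsection*{The obstruction}
When $w\neq1$ we have to rule out all solutions of \eqref{e:eq}, not only those of the form just described. We shall do so by means of Lemma \ref{l:obs}. For this we need a central involution of large commutator length that lies in the normal closure of $w$. A rank estimate provides one, for every group $Q$ and for each finite quotient in which $w$ survives.

\section{Central elements of large commutator length}\label{s:cl}

We fix $Q=\gen{X\mid\cR}$ and $h$, and put $m=4h+1$. From now on $F$ denotes the free group on $X\sqcup\{s_1,t_1,\dots,s_m,t_m\}$. For $w\in F$, define
\[
z(w)=\prod_{j=1}^m\big[[s_j,w],t_j\big]\in F.
\]

\begin{proposition}\label{p:cl}
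Let $w\in F(X)$ be non-trivial in $Q$. Then there is a homomorphism $\lambda:F\to P$, killing $\cR$, such that $\zeta=\lambda(z(w))$ is central in $P$, satisfies $\zeta^2=1$, and is not a product of $h$ commutators in $P$. If $w$ survives in a finite quotient of $Q$, then $P$ can be taken to be finite.
\end{proposition}

\begin{proof}
In the first case let $C=Q$ and $\Lambda=\Z[C]$. In the second, let $C$ be a finite quotient of $Q$ in which $w$ survives and let $\Lambda=\mathbb F_2[C]$. We continue to write $w$ for its image in $C$. Consider the group $H$ of block matrices
\[
(\gamma,u,v,Z):=\begin{pmatrix} I_m&u&Z\\ 0&\gamma&v\\ 0&0&I_m\end{pmatrix},
\]
where $\gamma\in C$, $u$ is a column of length $m$, $v$ is a row of length $m$, and $Z$ is an $m\times m$ matrix, all over $\Lambda$. The multiplication is
\[
(\gamma,u,v,Z)(\gamma',u',v',Z')=(\gamma\gamma',\ u\gamma'+u',\ v+\gamma v',\ Z+uv'+Z'),
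\]
so the elements $(1,0,0,Z)$ are central.

Let $e_1,\dots,e_m$ be the standard columns. Map $F$ to $H$ by sending $x\in X$ to $(x,0,0,0)$, $s_j$ to $(1,e_j,0,0)$ and $t_j$ to $(1,0,e_j^{T},0)$. This kills $\cR$. It sends $[s_j,w]$ to $(1,e_j(1-w^{-1}),0,0)$, and hence sends $z(w)$ to the central element
\[
\tilde\zeta=\big(1,0,0,(1-w^{-1})I_m\big).
\]
Let $P=H/\gen{\tilde\zeta^2}$, and let $\lambda:F\to P$ be the resulting map. In the second case $P=H$ is finite.

Suppose that $\zeta$ is a product of $h$ commutators in $P$. Then, for some odd integer $d$, the element $\tilde\zeta^d$ is a product of $h$ commutators in $H$. Let the $2h$ elements involved be $(\gamma_i,u_i,v_i,Z_i)$. Central factors do not affect commutators, so we may assume that each $Z_i=0$. Let $U$ be the $m\times2h$ matrix with columns $u_i$. The elements $(\gamma,u,v,Z)$ for which $u$ and all the columns of $Z$ lie in the right module $U\Lambda^{2h}$ form a subgroup of $H$. It follows that
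\begin{equation}\label{e:rank}
d(1-w^{-1})I_m=UY
\end{equation}
for some $2h\times m$ matrix $Y$ over $\Lambda$.

We compare ranks. In the first case, the rank of a matrix is the von Neumann dimension of the closure of its image, when it acts on columns with entries in $\ell^2(C)$; see \cite[Chapter 1]{Lueck}. In the second, it is the $\mathbb F_2$-dimension of its image on columns with entries in $\Lambda$, divided by $|C|$. In both cases the right-hand side of \eqref{e:rank} has rank at most $2h$. The kernel of $d(1-w^{-1})$ consists of the vectors fixed by $w$. It has dimension $1/|\gen w|\leq 1/2$, interpreted as $0$ if $w$ has infinite order. So the left-hand side has rank at least $m/2>2h$, a contradiction.
\end{proof}

\section{Sliding handles}\label{s:slide}

We shall describe all of our mapping classes as automorphisms of free groups that fix a boundary word. In each case it will be clear from the formulae that the map is surjective, and it is then an automorphism because finitely generated free groups are Hopfian.

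\subsection{Sliding one foot}
Let $\Phi$ be the free group with basis $x_1,\hat x_1,\dots,x_k,\hat x_k$ and let $\partial_x=[x_1,\hat x_1]\cdots[x_k,\hat x_k]$. We adjoin two more generators $p$ and $r$, which one should picture as the core and the meridian of a tube, and put $W=\Phi*\gen r$.

\begin{lemma}\label{l:slide}
There is a homomorphism $\Phi\to\Aut(\Phi*\gen{p,r})$, written $u\mapsto R_u$, such that for all $u\in\Phi$:
\begin{enumerate}
\item $R_u$ fixes $prp^{-1}$ and $r^{-1}\partial_x$, and hence fixes $[p,r]\partial_x$;
\item $R_u(W)=W$ and $R_u(p)\in pW$;
\item modulo the normal closure of $r$, the map $R_u$ fixes $\Phi$ pointwise and sends $p$ to $pu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the group of all automorphisms $R$ that satisfy (1) and (2) and fix $\Phi$ modulo $\ncl r$. For each such $R$ there is a unique $u(R)\in\Phi$ with $R(p)\equiv p\,u(R)$ modulo $\ncl r$, and $R\mapsto u(R)$ is a homomorphism. Since $\Phi$ is free, it is enough to show that this homomorphism is onto.

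Fix $i$, and let $\xi$ and $\eta$ be the conjugates $dx_id^{-1}$ and $d\hat x_id^{-1}$, where $d=\prod_{j<i}[x_j,\hat x_j]$. Together with the $x_j,\hat x_j$ for $j\neq i$, they form a basis of $\Phi$, and $\partial_x=[\xi,\eta]\prod_{j\neq i}[x_j,\hat x_j]$. Put $e=r^{-1}\xi$ and define $R$ by
\[
p\mapsto pe^{-1},\qquad r\mapsto ere^{-1},\qquad \xi\mapsto e\xi e^{-1},\qquad \eta\mapsto\eta r,
\]
fixing the other basis elements. Then $R$ fixes $prp^{-1}$ and $e$. It also fixes $\eta\xi^{-1}\eta^{-1}$, because $re=\xi$. It therefore fixes $r^{-1}[\xi,\eta]=e\cdot\eta\xi^{-1}\eta^{-1}$. So $R$ belongs to our group, and $u(R)=\xi^{-1}$.

Since $[\xi\eta,\eta]=[\xi,\eta]$, we can repeat this with $\xi\eta$ in place of $\xi$. Thus the image contains $\xi$ and $\eta$. By induction on $i$, it contains every $x_i$ and $\hat x_i$.
\end{proof}

We apply this first to the base of a bundle.

\begin{lemma}\label{l:third}
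Let $h\geq3$, and consider a monodromy datum with defect $\delta$ in which $A_i=B_i=1$ for all $i\geq3$. Let $K$ be a characteristic subgroup of $\pi$. Suppose that there are $A\in\gen{A_1,B_1,A_2,B_2}$ and $y\in\pi$ such that $y^{-1}A(y)$ is conjugate to $\delta$ in $\pi/K$. Then $\G/K\to\pi_1\Sigma_h$ splits.
\end{lemma}

\begin{proof}
Let $\G_2$ be the group defined by the datum $(A_1,B_1,A_2,B_2)$, and let $q:\G_2/K\to\pi_1\Sigma_2$ be the projection. The extension $\G/K$ is the pull-back of $\G_2/K$ along the map $\kappa_h:\pi_1\Sigma_h\to\pi_1\Sigma_2$ that kills $\alpha_i$ and $\beta_i$ for $i\geq3$. We must therefore lift $\kappa_h$ to $\G_2/K$. As $\kappa_h$ factors through $\kappa_3$, we may assume that $h=3$.

Let $a\in\G_2$ act on $\pi$ as $A$. Then $[y^{-1},a]=y^{-1}A(y)$. Conjugating, we find $b\in\pi/K$ and $a'\in\G_2/K$ with $[b,a']=\delta$, and so
\[
[a',b][\alpha_1,\beta_1][\alpha_2,\beta_2]=1\quad\text{in }\G_2/K.
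\]
Hence there is a homomorphism $\mu:\pi_1\Sigma_3\to\G_2/K$ that sends $\alpha_3$ to $a'$, sends $\beta_3$ to $b$, and sends the other four generators to the elements with the same names. The composite $q\mu$ agrees with $\kappa_3$ on every generator except perhaps $\alpha_3$.

Now apply Lemma \ref{l:slide} with $\Phi$ the free group on $\alpha_1,\beta_1,\alpha_2,\beta_2$ and with $(p,r)=(\alpha_3,\beta_3)$. By (1), each $R_u$ induces an automorphism of $\pi_1\Sigma_3$. Choose $u$ to represent $q(a')^{-1}$. Since $q\mu$ kills $\beta_3$, item (3) gives $q\mu R_u=\kappa_3$. So $\mu R_u$ is the required lift.
\end{proof}

\subsection{Sliding both feet}
We turn to the fibre. Let $k$ be the rank of the group $F$ of Section \ref{s:cl}, and identify $F$ with $\gen{x_1,\dots,x_k}<\Phi$. Take a second copy of $\Phi$, with basis $y_i,\hat y_i$ and boundary word $\partial_y$.

\begin{definition}
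The \emph{block} is the free group $D$ with basis $p,r,x_i,\hat x_i,y_i,\hat y_i$ $(1\leq i\leq k)$. Its \emph{boundary word} is $b=\partial_y^{-1}[p,r]\partial_x$.
\end{definition}

Given a homomorphism $\lambda:F\to P$ and an element $q\in P$, let $\lambda_q:D\to P$ be the homomorphism that sends $p$ to $q$, sends both $x_i$ and $y_i$ to $\lambda(x_i)$, and kills $r$ and all of the $\hat x_i,\hat y_i$. Observe that $\lambda_q(b)=1$.

\begin{lemma}\label{l:block}
There is an action of $F\times F$ on $D$, by automorphisms that fix $b$, such that
\[
\lambda_q\circ(u,v)=\lambda_{\lambda(u)^{-1}q\lambda(v)}
\]
for all $u,v\in F$ and all $\lambda$ and $q$.
\end{lemma}

\begin{proof}
Extend each $R_v$ to $D$ by fixing the $y_i$ and $\hat y_i$. Then $R_v$ fixes $b$. Let $\iota$ be the involution of $D$ defined by
\[
p\mapsto p^{-1},\qquad r\mapsto prp^{-1},\qquad x_i\leftrightarrow y_i,\qquad \hat x_i\leftrightarrow\hat y_i.
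\]
It inverts $b$, so $L_u=\iota R_u\iota$ also fixes $b$.

By Lemma \ref{l:slide}, the automorphism $R_v$ preserves $W$, fixes $\iota(W)$ pointwise, and multiplies $p$ on the right by an element of $W$. Consequently $L_u$ preserves $\iota(W)$, fixes $W$ pointwise, and multiplies $p$ on the left by an element of $\iota(W)$. It follows that $L_uR_v$ and $R_vL_u$ agree on $W$, on $\iota(W)$ and on $p$, and these generate $D$. So we may let $(u,v)$ act as $L_uR_v$. The formula follows from the identities $\lambda_qR_v=\lambda_{q\lambda(v)}$ and $\lambda_q\iota=\lambda_{q^{-1}}$.
\end{proof}

\section{The proof of Theorem \ref{t:enc}}\label{s:proof}

Let $M<F\times F$ be Mihailova's subgroup, generated by the pairs $(x_i,x_i)$ for $1\leq i\leq k$ and $(1,v)$ for $v\in\cR$. We list these generators as $\gamma_1,\dots,\gamma_N$. The subgroup $M$ contains $(u,u)$ for all $u\in F$, and hence contains $(1,v)$ for all $v$ in the normal closure $\ncl\cR\lhd F$. If $v\in\ncl\cR$ then $[s_j,v]\in\ncl\cR$, so the pair $(1,[[s_j,v],t_j])$ is the commutator of two elements of $M$, namely $(1,[s_j,v])$ and $(t_j,t_j)$. Thus
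\begin{equation}\label{e:MM}
(1,z(v))\in[M,M]\qquad\text{for all }v\in\ncl\cR.
\end{equation}

Put $J=2^N+1$ and $n=2J$. We shall prove the theorem for every
\[
g\geq 2m+2n(2k+1).
\]

\subsection*{Step 1: the fibre}
Let $l=\lfloor g/2\rfloor-n(2k+1)$, so that $l\geq m$. Take $n$ copies $D_1,\dots,D_n$ of the block, with boundary words $b_1,\dots,b_n$, and $2l$ further free generators $d_j,\hat d_j$. Define
\[
\Pi=\gen{d_1,\hat d_1,\dots,d_l,\hat d_l}*D_1*\cdots*D_n,\qquad c=[d_1,\hat d_1]\cdots[d_l,\hat d_l]\,b_1\cdots b_n.
\]
This is one half of the fibre. Let $\Pi'$ be a second copy of $\Pi$, and write $x'$ for the copy of $x\in\Pi$. We define a free group $\cF$, a word $\Omega\in\cF$ and an element $o\in\cF$ according to the parity of $g$.
\begin{itemize}
\item If $g$ is even, then $\cF=\Pi*\Pi'$, $\Omega=cc'$ and $o=c'$.
\item If $g$ is odd, then $\cF=\Pi*\Pi'*\gen{o,\tau}$, where $o$ and $\tau$ are new free generators, and $\Omega=c\,[o,\tau]\,c'$.
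\end{itemize}
In both cases $\Omega$ is a standard surface relator of genus $g$, and we take $\pi=\cF/\ncl\Omega$. An automorphism of $\cF$ that sends $\Omega$ to a conjugate of itself induces an orientation-preserving automorphism of $\pi$, for which we use the same name.

For $\gamma\in F\times F$ and $1\leq j\leq n$, let $\gamma^{(j)}$ be the automorphism of $\cF$ that acts on $D_j<\Pi$ as in Lemma \ref{l:block} and fixes all other basis elements. It fixes $b_j$, and hence fixes $c$ and $\Omega$. Automorphisms with different superscripts commute.

\subsection*{Step 2: the first handle}
We define a twist $T$ and a symmetry $\sigma$. In the following formulae $x$ ranges over $\Pi$. If $g$ is even,
\begin{align*}
T&:\ x\mapsto cxc^{-1},\quad x'\mapsto x';\\
\sigma&:\ x\mapsto x',\quad x'\mapsto x.
\end{align*}
If $g$ is odd,
\begin{align*}
T&:\ x\mapsto x,\quad x'\mapsto (co)x'(co)^{-1},\quad o\mapsto o,\quad \tau\mapsto co\tau o;\\
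\sigma&:\ x\mapsto\tau^{-1}x'\tau,\quad x'\mapsto x,\quad o\mapsto\tau^{-1}co\tau,\quad\tau\mapsto\tau.
\end{align*}
In the even case $T(\Omega)=\Omega$ and $\sigma(\Omega)=c'c$. In the odd case $T(\Omega)=(co)\Omega(co)^{-1}$ and $\sigma(\Omega)=\tau^{-1}c'co\tau o^{-1}$. All four of these words are conjugate to $\Omega$.

\begin{lemma}\label{l:defect}
In $\Aut(\pi)$ we have $[T,\sigma]=\ad(o^{-1})$.
\end{lemma}

\begin{proof}
We must check that $T\sigma=\ad(o^{-1})\,\sigma T$. If $g$ is even, then $o=c'=c^{-1}$ in $\pi$, and the values on the generators are
\[
\begin{array}{c|cc}
 & x & x'\\ \hline
\sigma T & ox'o^{-1} & x\\
T\sigma & x' & o^{-1}xo
\end{array}
\]
If $g$ is odd, then $\sigma(co)=\tau^{-1}c'co\tau=o$ in $\pi$, and the values are
\[
\begin{array}{c|cccc}
 & x & x' & o & \tau\\ \hline
\sigma T & \tau^{-1}x'\tau & oxo^{-1} & \tau^{-1}co\tau & oco\tau\\
T\sigma & o^{-1}\tau^{-1}x'\tau o & x & o^{-1}\tau^{-1}co\tau o & co\tau o
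\end{array}
\]
In each table the second row is obtained from the first by applying $\ad(o^{-1})$.
\end{proof}

We also need a shift of the blocks. Let $b_*=b_1\cdots b_n$. Define $\rho\in\Aut(\Pi)$ as follows: it fixes the $d_j$ and $\hat d_j$; for $j<n$ it carries $D_j$ to $D_{j+1}$ by the standard identification; and it carries $D_n$ to $b_*^{-1}D_1b_*$ by the standard identification followed by $\ad(b_*^{-1})$. Then
\[
\rho(b_*)=b_2\cdots b_n\cdot b_*^{-1}b_1b_*=b_*,
\]
so $\rho(c)=c$. Extend $\rho$ to $\cF$ by letting it act in the same way on $\Pi'$ and, if $g$ is odd, fix $o$ and $\tau$. It is immediate from the formulae for $T$ and $\sigma$ that $\rho$ commutes with both of them, and that each $\gamma^{(j)}$ commutes with $T$.

We define
\[
A_1=T\rho,\qquad B_1=\sigma.
\]
By Lemma \ref{l:defect}, $[A_1,B_1]=\ad(o^{-1})$. For $j<n$ one checks on generators that $\rho\gamma^{(j)}=\gamma^{(j+1)}\rho$; on $D_n$ this uses the fact that $\gamma^{(j+1)}$ fixes $b_*$ and $D_1$. Therefore
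\begin{equation}\label{e:shift}
A_1\gamma^{(j)}A_1^{-1}=\gamma^{(j+1)}\qquad(1\leq j<n).
\end{equation}

\subsection*{Step 3: the second handle}
We define
\[
A_2=\gamma_1^{(2)}\gamma_2^{(4)}\cdots\gamma_N^{(2^N)}.
\]
Note that $A_2$ acts trivially on the block $D_J$.

\begin{lemma}\label{l:neumann}
The group $\gen{A_1,A_2}$ contains $\gamma^{(J)}$ for every $\gamma\in[M,M]$.
\end{lemma}

\begin{proof}
By \eqref{e:shift}, this group contains
\[
\phi_i=A_1^{J-2^i}A_2A_1^{2^i-J}=\prod_{a=1}^N\gamma_a^{(J+2^a-2^i)}\qquad(1\leq i\leq N).
\]
All of the superscripts lie between $1$ and $n$, and $\phi_i$ acts on $D_J$ as $\gamma_i$. If $i\neq j$, then $2^a-2^i=2^{a'}-2^j$ only when $a=i$ and $a'=j$. So $J$ is the only superscript common to $\phi_i$ and $\phi_j$, and $[\phi_i,\phi_j]=[\gamma_i,\gamma_j]^{(J)}$. Moreover, $\phi_i^{\pm1}\gamma^{(J)}\phi_i^{\mp1}=(\gamma_i^{\pm1}\gamma\gamma_i^{\mp1})^{(J)}$. Thus the elements $\gamma\in M$ with $\gamma^{(J)}\in\gen{A_1,A_2}$ form a normal subgroup of $M$ that contains the commutators of the generators.
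\end{proof}

From now on, $p$ and $r$ denote the generators with those names in the block $D_J$. We shall slide a foot of this tube around $o$. Write $c=c_1[p,r]c_2$, where $c_2=\partial_x b_{J+1}\cdots b_n$ and $\partial_x$ is taken in $D_J$. Neither $c_1$ nor $c_2$ involves $p$ or $r$. Put
\[
\bar o=c_2oc_2^{-1},\qquad e=r^{-1}\bar o.
\]
If $g$ is even, let $\Theta=\gen{p,r}*c_2\Pi'c_2^{-1}$. If $g$ is odd, put $\bar\tau=\tau c_2^{-1}$ and let $\Theta=\gen{p,r,\bar o,\bar\tau}$. Then $\cF=\Theta*\Theta_0$, where $\Theta_0$ is generated by the basis elements of $\Pi$ other than $p$ and $r$, together with $\Pi'$ if $g$ is odd. Both $c_1$ and $c_2$ lie in $\Theta_0$, and
\begin{equation}\label{e:Omega}
\Omega=\begin{cases}
c_1\cdot prp^{-1}\cdot e\cdot c_2 & \text{if $g$ is even},\\
c_1\cdot prp^{-1}\cdot e\cdot c_2\cdot\bar\tau\bar o^{-1}\bar\tau^{-1}\cdot c' & \text{if $g$ is odd}.
\end{cases}
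\end{equation}
Let $\psi$ be the automorphism of $\cF$ that fixes $\Theta_0$ pointwise and is defined on $\Theta$ by
\[
p\mapsto pr^{-1}e^{-1},\qquad r\mapsto ere^{-1},
\]
together with
\[
\begin{cases}
y\mapsto eye^{-1}\ \text{ for all } y\in c_2\Pi'c_2^{-1} & \text{if $g$ is even},\\
\bar o\mapsto e\bar oe^{-1},\quad\bar\tau\mapsto\bar\tau r & \text{if $g$ is odd}.
\end{cases}
\]
As in the proof of Lemma \ref{l:slide}, it fixes each of the factors displayed in \eqref{e:Omega}, and so it fixes $\Omega$. Its essential property is that
\begin{equation}\label{e:psi}
p^{-1}\psi(p)=r^{-1}\bar o^{-1}r\quad\text{is conjugate to }o^{-1}.
\end{equation}

We can now bring in the word $w\in F(X)$. Define
\[
B_2=\psi\circ(1,z(w))^{(J)}.
\]
The automorphism $A_2$ fixes $c_2$, so it fixes $\Theta$ pointwise, and it preserves $\Theta_0$. It therefore commutes with $\psi$. It also commutes with $(1,z(w))^{(J)}$. Hence $[A_2,B_2]=1$, and
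\[
(A_1,B_1,A_2,B_2,1,\dots,1)
\]
is a monodromy datum with defect $\delta=o^{-1}$. Let $E_w\to\Sigma_h$ be the corresponding bundle, and let $\G=\pi_1E_w$. Only $B_2$ depends on $w$, and it is obtained by composing automorphisms from a fixed finite list according to the letters of $z(w)$. So the datum is computable from $w$.

\subsection*{Step 4: constructing sections}
Given a characteristic subgroup $K<\pi$, let $N_K$ be the kernel of the homomorphism $F\to\Aut(\pi/K)$ induced by $v\mapsto(1,v)^{(J)}$.

\begin{proposition}\label{p:split}
If $w\in N_K\ncl\cR$, then $\G/K\to\pi_1\Sigma_h$ splits.
\end{proposition}

\begin{proof}
Choose $v\in\ncl\cR$ with $v\equiv w$ modulo $N_K$. Then $z(v)\equiv z(w)$ modulo $N_K$. By \eqref{e:MM} and Lemma \ref{l:neumann}, the automorphism
\[
A=B_2\circ\big((1,z(v))^{(J)}\big)^{-1}=\psi\circ\big(1,z(w)z(v)^{-1}\big)^{(J)}
\]
lies in $\gen{A_1,A_2,B_2}$. It acts on $\pi/K$ in the same way as $\psi$. By \eqref{e:psi}, the element $p^{-1}A(p)$ is conjugate to $\delta$ in $\pi/K$, so Lemma \ref{l:third} applies.
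\end{proof}

If $w=1$ in $Q$, we may take $K=1$ and conclude that $E_w$ has a section.

Suppose that $w$ dies in every finite quotient of $Q$. If $K$ has finite index, then $F/N_K\ncl\cR$ is a finite group to which $Q$ maps, so $w$ dies there and $\G/K\to\pi_1\Sigma_h$ splits. Every homomorphism from $\G$ to a finite group factors through $\G/K$ for some characteristic subgroup $K$ of finite index in $\pi$. Thus \eqref{e:eq} is solvable in every finite quotient of $\G$, and $E_w$ has a profinite section by Lemma \ref{l:eq}.

\subsection*{Step 5: obstructing sections}
Suppose now that $w\neq1$ in $Q$. Let $\lambda:F\to P$ and $\zeta=\lambda(z(w))$ be as in Proposition \ref{p:cl}, with $P$ finite if $w$ survives in a finite quotient of $Q$. We define $f:\cF\to P$ as follows.
\begin{itemize}
\item On each block $D_j$, the map $f$ is $\lambda_1$, that is, $\lambda_q$ with $q=1$.
\item If $g$ is even, then $f(d_j)=\lambda([s_j,w])$ and $f(\hat d_j)=\lambda(t_j)$ for $j\leq m$, and $f$ kills $d_j$ and $\hat d_j$ for $j>m$.
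\item If $g$ is odd, then $f(o)=\zeta$, and $f$ kills $\tau$ and all of the $d_j$ and $\hat d_j$.
\item In both cases $f(x')=f(x)$ for all $x\in\Pi$.
\end{itemize}
Since $f(b_j)=1$, we have $f(c)=f(c')=\zeta$ if $g$ is even, and $f(c)=f(c')=1$ if $g$ is odd. In both cases $f(\Omega)=1$ and $f(o)=\zeta$. So $f$ descends to $\pi$, and $f(\delta)=\zeta$.

We claim that $f$ is invariant under the monodromy datum. The formulae of Step 2 show that $fT=f\sigma=f$, because $\zeta$ is central and $\zeta^2=1$. We have $f\rho=f$ because $f$ is the same on all blocks and kills $b_*$. This deals with $A_1$ and $B_1$. Each generator $(u,v)$ of $M$ satisfies $\lambda(u)=\lambda(v)$, so $fA_2=f$ by Lemma \ref{l:block}.

Finally, consider $B_2$. Since $f(r)=1$ and $f(e)=\zeta$ is central, $f\psi$ agrees with $f$ on $\Theta_0$ and on all of the listed generators of $\Theta$ other than $p$, while $f\psi(p)=\zeta^{-1}$. As $c_2\in\Theta_0$, it follows that $f\psi$ agrees with $f$ on every element of the original basis of $\cF$ other than $p$. In particular, its restriction to $D_J$ is $\lambda_{\zeta^{-1}}$. By Lemma \ref{l:block},
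\[
\lambda_{\zeta^{-1}}\circ(1,z(w))=\lambda_{\zeta^{-1}\zeta}=\lambda_1.
\]
Therefore $fB_2=f$, and the claim is proved.

Lemma \ref{l:obs} now shows that $E_w$ has no section, and that it has no profinite section if $w$ survives in a finite quotient of $Q$. This completes the proof of Theorem \ref{t:enc}. \qed

\section{Undecidable properties of surface bundles}\label{s:cons}

\subsection{Sections and profinite sections}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:prof}]
Apply Theorem \ref{t:enc} to the group of Theorem \ref{t:seed}(1). The set of words $w$ for which $E_w$ has a section is the set of words that represent the identity, which is recursively enumerable but not recursive. This proves Theorem \ref{t:main}. If instead we use the group of Theorem \ref{t:seed}(2), then the set of words $w$ for which $E_w$ has a profinite section is not recursive. This proves Theorem \ref{t:prof}.
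\end{proof}

One can restate Theorem \ref{t:main} as a result about surfaces in $4$-manifolds.

\begin{corollary}
Let $g$ and $h$ be as in Theorem \ref{t:main}. No algorithm can decide whether the total space of a given $\Sigma_g$-bundle over $\Sigma_h$ contains a smoothly embedded, closed, connected, oriented surface of genus $h$ whose algebraic intersection number with the fibre is $1$.
\end{corollary}

\begin{proof}
If there is a section then there is a smooth one, and its image is such a surface. Conversely, such a surface projects to $\Sigma_h$ with degree one. The induced map of fundamental groups is then surjective, and it is an isomorphism because surface groups are Hopfian. So \eqref{e:ext} splits.
\end{proof}

\subsection{Finite and nilpotent obstructions}

\begin{proof}[Proof of Theorem \ref{t:local}]
Let $Q$ be an infinite, finitely presented group with no non-trivial finite quotients, for instance Higman's group \cite{Higman}, and let $w$ be a word that is non-trivial in $Q$. By Theorem \ref{t:enc}, the bundle $E=E_w$ has a profinite section but no section.

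Let $K<\pi$ be normal in $\G=\pi_1E$, with $\pi/K$ finite or nilpotent. A splitting passes to quotients, so we may assume that $K$ is either a characteristic subgroup of finite index or a term of the lower central series. The first case was dealt with in Step 4.

In the second case, Lemma \ref{l:slide} shows that the automorphisms $(1,v)^{(J)}$ act trivially on the successive quotients of a filtration
\[
0<V_1<V_2<H_1(\pi,\Z),
\]
where $V_1$ is spanned by $r$, and $V_2$ is spanned by all of the basis elements of $\cF$ other than $p$. Each lower central factor of $\pi$ is a quotient of a tensor power of $H_1(\pi,\Z)$. So there is a finite normal series of $\pi/K$ on whose factors all of these automorphisms act trivially. The stability group of such a series is nilpotent \cite{Hall}, so $F/N_K$ is nilpotent. The group $F/N_K\ncl\cR$ is therefore finitely generated and nilpotent, hence residually finite, and the image of $Q$ in it must be trivial. Thus $w\in N_K\ncl\cR$, and Proposition \ref{p:split} applies.
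\end{proof}

\subsection{Bases of small genus}
Our construction of sections uses a handle with trivial monodromy, in addition to the two handles that carry the defect and the word. It therefore says nothing about the two remaining cases.

\begin{question}
Is there an algorithm that decides whether a surface bundle over the torus has a section? Is there one for bundles over the surface of genus two?
\end{question}

\end{document}
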